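\documentclass{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath, amsthm, amssymb}
\usepackage{enumerate}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\gen}[1]{\langle #1 \rangle}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{example}[thm]{Example}

\begin{document}

\title{The 2-groups that contain a Hadamard difference set}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Turyn showed in 1965 that a group of order $2^{2d+2}$ containing a Hadamard difference set has no cyclic quotient of order $2^{d+3}$, and Dillon showed in 1985 that it has no dihedral quotient of that order.
Applebaum, Clikeman, Davis, Dillon, Jedwab, Rabbani, Smith and Yolland constructed difference sets in $2$-groups having a suitable large normal abelian subgroup, and asked whether the two classical conditions are always sufficient.
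We prove that they are. This settles the existence problem for difference sets in $2$-groups of all orders.
The proof combines repeated splitting along central involutions with a noncommutative form of Golay's recursion for complementary sequences, and uses no computer search.
\end{abstract}

\section{Motivation and Overview}
\label{sec:intro}

A $(v,k,\lambda)$ \emph{difference set} in a group $G$ of order $v$ is a subset of size $k$ whose quotients $xy^{-1}$ cover each nonidentity element of $G$ exactly $\lambda$ times.
Up to complementation, a nontrivial difference set in a $2$-group has the \emph{Hadamard} parameters
\[
(v,k,\lambda) = (2^{2d+2},\ 2^{2d+1}-2^d,\ 2^{2d}-2^d)
\]
(see \cite[Chapter II, Theorem 3.17]{bjl}).
For $F=\sum_g f_g g$ in the group ring $\Z G$, put $F^{(-1)}=\sum_g f_g g^{-1}$.
Represent a subset of $G$ by the element $D$ of $\Z G$ having coefficient $-1$ on the subset and $+1$ elsewhere. Then the Hadamard difference sets and their complements are the $\{\pm1\}$-valued solutions of
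\[
DD^{(-1)}=|G|.
\]
Following \cite{applebaum}, we write ${\cal H}$ for the class of groups in which such a solution exists.

Two obstructions to membership of a $2$-group in ${\cal H}$ are known.

\begin{thm}[Turyn 1965 \cite{turyn}, Dillon 1985 \cite{dillon}]
\label{thm:necessary}
A group of order $2^{2d+2}$ in ${\cal H}$ has no cyclic quotient, and no dihedral quotient, of order greater than $2^{d+2}$.
\end{thm}

On the constructive side, Kraemer \cite{kraemer} showed that Turyn's condition is sufficient for abelian groups; other proofs were given by Jedwab \cite{jedwab} and by Davis and Jedwab \cite{unifying}.
Drisko \cite{drisko} extended McFarland's construction \cite{mcfarland} to all groups of order $2^{2d+2}$ with a normal subgroup $C_2^{d+1}$.
The following theorem contains the results of both Kraemer and Drisko, and is the closest predecessor of this paper.

\begin{thm}[Applebaum et al.\ 2023 \cite{applebaum}]
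\label{thm:applebaum}
Suppose $2\le r\le d+1$. If a group $G$ of order $2^{2d+2}$ has a normal abelian subgroup whose rank is $r$, whose index is $2^r$, and whose exponent is at most $2^{d-r+2}$, then $G\in{\cal H}$.
\end{thm}

Outside the range of Theorem~\ref{thm:applebaum}, there are product constructions and transfer methods \cite{dillon, applebaum, transfer}, and constructions in particular groups of high exponent due to Liebler and Smith \cite{lieblersmith}, Davis and Smith \cite{davissmith}, and Davis and Iiams \cite{davisiiams}.
By combining such methods with extensive computation, the authors of \cite{applebaum} established that the conditions of Theorem~\ref{thm:necessary} are sufficient for $d\le3$. They asked whether this remains true for every $d$. We show that it does.

\begin{thm}[Main Result]
\label{thm:main}
Let $d$ be a nonnegative integer and let $G$ be a group of order $2^{2d+2}$. Then $G\in{\cal H}$ if and only if $G$ has no cyclic or dihedral quotient of order greater than $2^{d+2}$.
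\end{thm}

For instance, a group of order $1024$ lies in ${\cal H}$ exactly when it maps onto neither the cyclic nor the dihedral group of order $128$.
Our method can be seen in the last group of order $64$ to have been settled historically.

\begin{example}
\label{ex:modular}
Let $G=\gen{x,t : x^{32}=t^2=1,\ txt^{-1}=x^{17}}$. Put $z=x^{16}$, $g=x^8$ and $\chi=(1-z)(1+t)$.
Conjugation by an odd power of $x$ sends $\chi$ to $\chi'=(1-z)(1-t)$, and $\chi\chi'=0$. Using the entries of the matrix
$\left(\begin{smallmatrix}1+g&1-g\\1-g&1+g\end{smallmatrix}\right)$, whose rows are orthogonal, form
\[
F_1=(1+g)\chi+(1-g)\chi x^3+x(1-g)\chi+x(1+g)\chi x^3 .
\]
Then $F_1$ is $\{\pm1\}$-valued on $\{1,x,x^3,x^4\}\gen{g,t}$, and $F_1F_1^{(-1)}=16(\chi+\chi')=32(1-z)$.
The group $G/\gen z$ is abelian, and we fill the other four cosets of $\gen{g,t}$ with the four characters of $\gen{g,t}/\gen z$:
\[
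F_0=(1+z)\big(x^2(1+g)(1+t)+x^5(1+g)(1-t)+x^6(1-g)(1+t)+x^7(1-g)(1-t)\big).
\]
Then $F_0F_0^{(-1)}=32(1+z)$ and $F_0F_1^{(-1)}=0$, so $D=F_0+F_1$ satisfies $DD^{(-1)}=64$.
\end{example}

Up to translation, the partition of $G$ in Example~\ref{ex:modular} is that of Liebler and Smith, as presented in \cite[Section~4.4]{applebaum}.
Our starting point is that $F_1$ has an analogue in any $2$-group with a noncentral normal four-group (a subgroup $C_2^2$). The $2\times2$ matrix is supplied by Golay's recursion \cite{golay}, which needs no commutativity.
A central four-group instead allows us to pass to two smaller groups, as in the known recursive constructions.
A $2$-group with no normal four-group at all is cyclic, dihedral, semidihedral or generalized quaternion, and this is where the two obstructions enter.
Most of the work lies in arranging that the supports of the resulting pieces partition the group.

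The paper is arranged as follows.
Section~\ref{sec:perfect} gives the splitting and Golay constructions.
Section~\ref{sec:balanced} treats the \emph{balanced} groups, in which all supports can be taken to be cosets of subgroups; these include the groups of Theorem~\ref{thm:applebaum}.
Section~\ref{sec:tight} shows that the other groups have a rigid structure, which we call \emph{tight}, and Section~\ref{sec:pieces} constructs the pieces needed for them.
Section~\ref{sec:proof} assembles the proof of Theorem~\ref{thm:main}, and Section~\ref{sec:future} lists some open problems.

All groups from now on are finite $2$-groups. We write $|g|$ for the order of an element $g$, and $g^h=h^{-1}gh$. The commutator and Frattini subgroups of $\Gamma$ are $\Gamma'$ and $\Phi(\Gamma)$. We often use the same letter for an element and its image in a quotient. Note that every square in $\Gamma$ centralizes every normal four-group of $\Gamma$.

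\section{Perfect Sets}
\label{sec:perfect}

In this section we describe the pieces from which difference sets will be built. It is enough to keep track of their supports.

\begin{defn}
Let $S$ be a subset of a group $\Gamma$, and consider elements $F\in\Z\Gamma$ that are $\{\pm1\}$-valued on $S$ and zero elsewhere.
The set $S$ is \emph{perfect} if some such $F$ satisfies $FF^{(-1)}=|S|$.
For a central involution $z$ of $\Gamma$, the set $S$ is \emph{$z$-perfect} if some such $F$ satisfies
\[
zF=-F \quad\mbox{and}\quad FF^{(-1)}=|S|(1-z).
\]
For a normal subgroup $L$, we say that $S$ is perfect (or $z$-perfect) \emph{modulo $L$} if $S$ is a union of cosets of $L$ and its image in $\Gamma/L$ is perfect (or $zL$-perfect).
\end{defn}

Thus a perfect set is the support of a perfect ternary array, and $\Gamma\in{\cal H}$ exactly when $\Gamma$ is a perfect subset of itself.
The set $\{1\}$ is perfect and $\gen z$ is $z$-perfect.
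Both properties are preserved on replacing $S$ by a \emph{translate} $gSh$, and on enlarging the ambient group (with $z$ still central).

The following splitting principle is familiar from the abelian constructions of \cite{jedwab, unifying}, and a form of part $(i)$ appears in \cite[Section~4.4]{applebaum}.

\begin{lemma}
\label{lem:split}
Let $z$ be a central involution of $\Gamma$, and let $S$ be the union of disjoint subsets $S_0,S_1$ of equal size.
\begin{enumerate}[$(i)$]
\item If $S_0$ is perfect modulo $\gen z$ and $S_1$ is $z$-perfect, then $S$ is perfect.
\item Let $\gen{z,t}$ be a central four-group. If $S_0$ is $z$-perfect modulo $\gen t$ and $S_1$ is $z$-perfect modulo $\gen{tz}$, then $S$ is $z$-perfect.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $F_0,F_1\in\Z\Gamma$ be the functions given by the hypotheses, pulled back to $\Gamma$ where necessary.
In $(i)$ we have $zF_0=F_0$ and $zF_1=-F_1$, so the cross terms $F_0F_1^{(-1)}$ and $F_1F_0^{(-1)}$ vanish. Also
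\[
F_0F_0^{(-1)}=|S_0|(1+z), \qquad F_1F_1^{(-1)}=|S_1|(1-z).
\]
In $(ii)$ we have $tF_0=F_0$ and $tF_1=-F_1$, so the cross terms again vanish. Also
\[
F_0F_0^{(-1)}=|S_0|(1-z)(1+t), \qquad F_1F_1^{(-1)}=|S_1|(1-z)(1-t).
\]
In each case $F=F_0+F_1$ is as required.
\end{proof}

A \emph{cube} in a group is a product set $\{1,g_1\}\{1,g_2\}\cdots\{1,g_n\}$ having $2^n$ distinct elements, where $n\ge0$.
Every $2$-group is a cube, as is seen from a chain of subgroups with successive indices $2$. Hence the preimage of a cube under a surjective homomorphism is a cube.
To a cube we attach the matrix
\begin{equation}
\label{eqn:golay}
A=(A_{ij})_{i,j\in\{0,1\}}=H\begin{pmatrix}1&0\\0&g_1\end{pmatrix}H\cdots H\begin{pmatrix}1&0\\0&g_n\end{pmatrix}H,
\qquad\mbox{where } H=\begin{pmatrix}1&1\\1&-1\end{pmatrix}.
\end{equation}
This is the standard matrix form of Golay's recursion \cite{golay}.
Each entry $A_{ij}$ is $\{\pm1\}$-valued on the cube and zero elsewhere.
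Since $HH^T=2I$ and the diagonal factors are unitary, we have
\begin{equation}
\label{eqn:unitary}
\sum_{j}A_{ij}A_{i'j}^{(-1)}=\begin{cases}2^{n+1}&\mbox{if $i=i'$},\\0&\mbox{if $i\ne i'$},\end{cases}
\end{equation}
whether or not the $g_i$ commute.

\begin{prop}
\label{prop:golay}
Let $z$ be a central involution of $\Gamma$, and let $E$ be a noncentral normal four-group containing $z$, with centralizer $C$.
Let $X\subseteq C$ be the preimage of a cube in $C/E$, and let $a,b\in\Gamma\setminus C$.
If $S=\{1,a\}X\{1,b\}$ has size $4|X|$, then $S$ is $z$-perfect.
\end{prop}
\begin{proof}
Write $E=\gen{z,t}$, $\chi=(1-z)(1+t)$ and $\chi'=(1-z)(1-t)$. Then $\chi^{(-1)}=\chi$, $\chi^2=4\chi$ and $\chi\chi'=0$.
Elements of $C$ commute with $\chi$. Elements outside $C$ conjugate $t$ to $tz$, and so $\chi$ to $\chi'$. In particular $\chi b^{\pm1}\chi=0$.

Write $X=\{1,g_1\}\cdots\{1,g_n\}E$, where $g_i\in C$ and $|X|=2^{n+2}$. With $A$ as in \eqref{eqn:golay}, put
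\[
F=\sum_{i,j\in\{0,1\}}a^iA_{ij}\,\chi\, b^j.
\]
The four summands are $\{\pm1\}$-valued on the four disjoint sets $a^iXb^j$, and $zF=-F$. By \eqref{eqn:unitary},
\begin{align*}
FF^{(-1)}&=\sum_{i,j,i',j'}a^iA_{ij}\,\chi b^{j-j'}\chi\,A_{i'j'}^{(-1)}a^{-i'}
=4\sum_{i,i'}a^i\Big(\sum_jA_{ij}A_{i'j}^{(-1)}\Big)\chi\, a^{-i'}\\
&=2^{n+3}(\chi+\chi')=2^{n+4}(1-z)=|S|(1-z). \qedhere
\end{align*}
\end{proof}

\begin{cor}
\label{cor:golay}
Let $\Gamma,z,E,C$ be as in Proposition~$\ref{prop:golay}$.
\begin{enumerate}[$(i)$]
\item Let $M$ be a normal subgroup with $E\le M\not\le C$. Then the preimage of each cube of size at least $2$ in $\Gamma/M$ is $z$-perfect.
\item If $\Gamma/E$ is not cyclic, then $\Gamma$ is $z$-perfect.
\end{enumerate}
\end{cor}
\begin{proof}
$(i)$ The subgroup $C$ has index $2$, and each coset of $M$ meets both $C$ and its complement. So the preimage can be written as $\{1,g_1\}\cdots\{1,g_n\}M$ with $g_1,\dots,g_{n-1}\in C$ and $g_n\notin C$.
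Apply Proposition~\ref{prop:golay} with $a\in M\setminus C$, $b=g_n$ and $X=\{1,g_1\}\cdots\{1,g_{n-1}\}(M\cap C)$.

$(ii)$ Apply $(i)$ to a maximal subgroup $M\ne C$ containing $E$.
\end{proof}

We also need the well-known use of Golay pairs in quaternion groups; see \cite{schmidt}.

\begin{lemma}
\label{lem:quaternion}
Let $B$ be a cyclic subgroup of $\Gamma$ containing the central involution $z$. Suppose $s\notin B$ inverts $B$ and $s^2=z$.
If $X$ is the preimage of a cube in $B/\gen z$, then $X\{1,s\}$ is $z$-perfect.
\end{lemma}
\begin{proof}
Write $X=\{1,g_1\}\cdots\{1,g_n\}\gen z$ with $|X|=2^{n+1}$, and put $F=(A_{00}+A_{01}s)(1-z)$ with $A$ as in \eqref{eqn:golay}. By \eqref{eqn:unitary},
\[
FF^{(-1)}=2\big(2^{n+1}+A_{00}A_{01}(s+s^{-1})\big)(1-z)=2^{n+2}(1-z),
\]
because $s+s^{-1}=s(1+z)$.
\end{proof}

\section{Balanced Groups}
\label{sec:balanced}

Call a $2$-group \emph{narrow} if it has order at least $8$ and is cyclic, dihedral, semidihedral or generalized quaternion.
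We use the following two classical results, the second of which is due to Taussky.

\begin{thm}[{\cite[Theorems 5.4.10 and 5.4.5]{gorenstein}}]
\label{thm:classical}
Let $\Gamma$ be a $2$-group of order at least $8$. If $\Gamma$ has no normal four-group, or if $|\Gamma:\Gamma'|=4$, then $\Gamma$ is narrow.
\end{thm}

We also use the following facts, which can be read from the usual presentations.
A noncyclic narrow group has a cyclic maximal subgroup $\gen x$, commutator and Frattini subgroup $\gen{x^2}$, and center of order $2$.
Each element outside $\gen x$ inverts $x^2$, and its square is central and depends only on its coset of $\gen{x^2}$.
If the order is at least $16$, then the quotient by the center is dihedral, and the other two maximal subgroups are dihedral or quaternion.

Let $W(\Gamma)$ be the subgroup generated by the commutators and fourth powers of $\Gamma$, and let $2^{w(\Gamma)}$ be its exponent.
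We have $W(K)\le W(\Gamma)$ for $K\le\Gamma$, and $W(\Gamma/L)=W(\Gamma)L/L$ for $L$ normal.
The exponent of $\Gamma$ is at most $2^{w(\Gamma)+2}$.
If $\Gamma$ is narrow of order $2^n$, then $W(\Gamma)$ is cyclic of index $4$, so $w(\Gamma)=n-2$. Unlike the exponent, $w$ therefore treats cyclic and dihedral groups of the same order alike.

\begin{defn}
A group $\Gamma$ of order $2^{2m}$ or $2^{2m+1}$ is \emph{balanced} if $m=0$ or $w(\Gamma)\le m-1$.
\end{defn}

A balanced group is not narrow. We shall show that balanced groups can be handled by a recursion through subgroups.

\begin{lemma}
\label{lem:descend}
Let $\Gamma$ be a group of order $2^n\ge8$ that is not narrow. Put $W=W(\Gamma)$ and $w=w(\Gamma)$.
\begin{enumerate}[$(i)$]
\item Each central involution lies in a normal four-group, and $|\Gamma:W|\ge8$.
\item If $|W|<2^{2w}$, then all cyclic subgroups of $W$ of order $2^w$ contain the same involution, which is central in $\Gamma$.
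\item If $2w\ge n-2$, then $w(\Gamma/E)=w-1$ for some normal four-group $E$.
\end{enumerate}
\end{lemma}
\begin{proof}
$(i)$ By Theorem~\ref{thm:classical} there is a normal four-group. It contains a central involution $t$, and a central involution $z$ outside it lies in the normal four-group $\gen{z,t}$.
If $|\Gamma:W|\le4$, then $\Gamma/\Gamma'$ is cyclic or a four-group, and so $\Gamma$ is narrow.

$(ii)$ Any two such subgroups meet nontrivially, since their product set lies in $W$. The common involution is fixed by conjugation.

$(iii)$ By $(i)$ we have $|W|\le2^{n-3}<2^{2w}$. Choose $E$ to contain the involution given by $(ii)$. Then $w(\Gamma/E)\le w-1$, and equality holds because $E$ has exponent $2$.
\end{proof}

\begin{lemma}
\label{lem:sixteen}
Let $\Lambda$ be balanced of order $2^{2m}$, where $m\ge2$. Then $\Lambda$ has a normal subgroup $N$ of exponent at most $2^{m-2}$ such that $\Lambda/N$ is balanced of order $16$. Moreover $w(K)\le m-2$ for some maximal subgroup $K$ of $\Lambda$.
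\end{lemma}
\begin{proof}
For $m=2$ take $N=1$. For $m>2$ there is a normal four-group $E$ with $\Lambda/E$ balanced: use Lemma~\ref{lem:descend}~$(iii)$ if $w(\Lambda)=m-1$, and take any normal four-group otherwise. The existence of $N$ follows by induction.

The group $\Lambda/N$ has a normal four-group, whose centralizer has index at most $2$. So $\Lambda/N$ has a noncyclic abelian subgroup $K/N$ of order $8$, and then $W(K)\le N$.
\end{proof}

\begin{lemma}
\label{lem:maximal}
Let $\Gamma$ be balanced of order $2^{2m+1}$, where $m\ge2$, and let $E$ be a central four-group. Then $w(K)\le m-2$ for some maximal subgroup $K$ containing $E$.
\end{lemma}
\begin{proof}
We may assume $w(\Gamma)=m-1$, since otherwise any maximal subgroup containing $E$ will do.
If a maximal subgroup $K$ does not contain $E$, then $\Gamma\cong K\times C_2$ and $w(K)=m-1$. It is therefore enough to find any maximal subgroup with $w(K)\le m-2$. Put $W=W(\Gamma)$.

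\begin{description}
\item[Case 1: $|\Gamma:W|\ge16$.]
By Lemma~\ref{lem:descend}~$(ii)$, there is an involution $c$ such that $g^{2^{m-2}}\in\gen c$ for all $g\in W$.
Choose an involution $u\ne c$ in $E$.
Lemma~\ref{lem:sixteen}, applied to $\Gamma/\gen u$, gives a maximal subgroup $K$ such that $g^{2^{m-2}}\in\gen u$ for all $g\in W(K)$.
Since $\gen c\cap\gen u=1$, we have $w(K)\le m-2$.

\item[Case 2: $|\Gamma:W|=8$.]
Let $u_1,u_2$ be distinct involutions in $E$.
Lemma~\ref{lem:sixteen}, applied to $\Gamma/\gen{u_i}$, gives a normal subgroup $M_i$ of index $16$ such that $\Gamma/M_i$ is not narrow and $g^{2^{m-2}}\in\gen{u_i}$ for all $g\in M_i$.
By Lemma~\ref{lem:descend}~$(i)$ we have $|\Gamma:WM_i|\ge8$, so $M_i$ is a subgroup of index $2$ in $W$.
Hence $M=M_1\cap M_2$ has exponent at most $2^{m-2}$, and $W/M$ is a central elementary abelian subgroup of $\Gamma/M$ of order at most $4$.

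We claim there is a four-group $K/W$ in $\Gamma/W$ with $K/M$ abelian.
If $\Gamma/W=\gen{gW}\times\gen{hW}\cong C_4\times C_2$, take $K=\gen{g^2,h}W$, noting that $[g^2,h]\equiv[g,h]^2\equiv1$ modulo $M$.
Otherwise $\Gamma/W\cong C_2^3$, and commutation induces a linear map from the $3$-dimensional space $\bigwedge^2(\Gamma/W)$ to $W/M$.
Its kernel contains a nonzero element. Every element of the exterior square of a $3$-dimensional space is decomposable, so this element has the form $gW\wedge hW$, and we take $K=\gen{g,h}W$.

Now $K/M$ is abelian of exponent at most $4$, so $W(K)\le M$ and $w(K)\le m-2$. \qedhere
\end{description}
\end{proof}

\begin{thm}
\label{thm:balanced}
A balanced group of order $2^{2m+1}$ is $z$-perfect for each of its central involutions $z$. A balanced group of order $2^{2m}$ is a perfect subset of itself.
\end{thm}
\begin{proof}
We prove the first statement by induction on $m$, the case $m=0$ being trivial. Let $\Gamma$ be balanced of order $2^{2m+1}$, where $m\ge1$.

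Suppose the center of $\Gamma$ is noncyclic, as is always the case when $m=1$. Let $E=\gen{z,t}$ be a central four-group.
Take $K=E$ if $m=1$, and take $K$ from Lemma~\ref{lem:maximal} otherwise.
Then $K/\gen t$ and $K/\gen{tz}$ are balanced of order $2^{2m-1}$, and so are $z$-perfect.
Apply Lemma~\ref{lem:split}~$(ii)$ to the two cosets of $K$.

Suppose instead that the center is cyclic, so that $m\ge2$. By Lemma~\ref{lem:descend}~$(i)$, $z$ lies in a normal four-group $E$, which is noncentral.
If $\Gamma=\gen gE$ for some $g$, then $g^2$ is a nonidentity central element, so $z\in\gen g$ and $|g|\ge2^{2m}$. This gives the contradiction $w(\Gamma)\ge2m-2>m-1$.
Hence $\Gamma/E$ is not cyclic, and Corollary~\ref{cor:golay}~$(ii)$ applies.

For the second statement, let $G$ be balanced of order $2^{2m}$. Then $G\times\gen z$ is balanced and so $z$-perfect. The corresponding function is $D(1-z)$ for a $\{\pm1\}$-valued function $D$ on $G$, and $DD^{(-1)}=|G|$.
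\end{proof}

Theorem~\ref{thm:balanced} already contains Theorem~\ref{thm:applebaum}, without the hypotheses that the normal subgroup $K$ be abelian and of rank $r$. Indeed $W(G/K)$ has order at most $2^{r-2}$, so $w(G)\le(r-2)+(d-r+2)=d$.

\section{Tight Groups}
\label{sec:tight}

We now describe the groups of square order that are not balanced.

\begin{defn}
\label{defn:tight}
Let $k\ge0$ and $e\ge3$. A \emph{tight group with parameters $(k,e)$} is a group $\Gamma$, together with normal subgroups
$1=N_0<N_1<\dots<N_k=N<\Gamma^+$ of $\Gamma$, such that
\begin{enumerate}[$(a)$]
\item each $N_j/N_{j-1}$ is a four-group,
\item $\Gamma/N$ is narrow of order $2^e$, and $\Gamma^+/N$ is a cyclic subgroup of largest order in it,
\item $|g|=2^k|gN|$ for all $g\in\Gamma^+\setminus N$, where $|gN|$ is the order in $\Gamma/N$.
\end{enumerate}
It has \emph{cyclic type} if $\Gamma^+=\Gamma$, and \emph{dihedral type} otherwise. A \emph{rotation} is an element $x$ with $\Gamma^+=\gen xN$.
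\end{defn}

Given a rotation $x$, let $h_j$ be an element of order $2^{j+1}$ in $\gen x$ for $0\le j\le k$. Each $h_j$ is a square, because $|x|\ge2^{k+2}$. Put
\[
c=h_0,\qquad N_j^*=\gen{h_j}N_j,\qquad N^*=N_k^*.
\]
The next lemma and its proof show that $c$ and the $N_j^*$ do not depend on $x$. We use this notation for every tight group.

\begin{lemma}
\label{lem:tight}
Let $\Gamma$ be tight with parameters $(k,e)$.
\begin{enumerate}[$(i)$]
\item The involution $c$ is central, and lies in $\gen g$ for every $g\in\Gamma^+\setminus N$.
\item Each $N_j^*$ is normal in $\Gamma$ and contains $N_j$ with index $2$. For $j\ge1$ we have $N_{j-1}^*<N_j$, $N_j^*/N_{j-1}\cong C_4\times C_2$ and $N_j^*/N_{j-1}^*\cong C_2^2$.
\item A normal subgroup $L$ lies in $N$ if $c\notin L$, or if $L$ has exponent at most $2^k$.
\item $w(\Gamma)=k+e-2$.
\end{enumerate}
\end{lemma}
\begin{proof}
$(i)$ The subgroup $\gen x$ has index $2^k$ in $\Gamma^+$ and $|g|>2^k$, so $\gen g\cap\gen x\ne1$. Taking $g$ to be a conjugate of $x$ shows that $c$ is central.

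$(ii)$ Factoring out a four-group at most halves the order of an element. So $(c)$ implies that $\gen x\cap N_j$ has order $2^j$, and that $\Gamma/N_j$ is tight with parameters $(k-j,e)$.
By $(i)$, $h_jN_j$ is a central involution of $\Gamma/N_j$.
Modulo $N_{j-1}$, the square $h_j$ has order $4$ and centralizes the four-group $N_j/N_{j-1}$, and $h_j^2$ generates $N_{j-1}^*/N_{j-1}$. The assertions follow.

$(iii)$ By $(i)$ or $(c)$ we have $L\cap\Gamma^+\le N$. So the normal subgroup $LN/N$ of $\Gamma/N$ meets $\Gamma^+/N$ trivially. Since $\Gamma^+/N$ contains the center of $\Gamma/N$, it follows that $LN/N=1$.

$(iv)$ The image of $W(\Gamma)$ in $\Gamma/N$ is the subgroup of order $2^{e-2}$ of $\Gamma^+/N$, and $N$ has exponent at most $2^k$. Now use $(c)$.
\end{proof}

\begin{prop}
\label{prop:tight}
Let $\Gamma$ be a group of order $2^n>1$ with $2w(\Gamma)\ge n$. Then $\Gamma$ is tight with parameters $(k,e)$, where $e=2w(\Gamma)+4-n\ge4$ and $k=(n-e)/2$.
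\end{prop}
\begin{proof}
The hypothesis gives $W(\Gamma)\ne1$, so $w(\Gamma)\le n-2$ and hence $n\ge4$.
We use induction on $n$. If $\Gamma$ is narrow, then $e=n$ and we take $N=1$.
Otherwise Lemma~\ref{lem:descend}~$(iii)$ gives a normal four-group $N_1$ with $w(\Gamma/N_1)=w(\Gamma)-1$. By induction $\Gamma/N_1$ is tight with parameters $(k-1,e)$.
Taking preimages gives subgroups of $\Gamma$ satisfying $(a)$ and $(b)$.

To prove $(c)$, choose $v\in W(\Gamma)$ of order $2^{w(\Gamma)}=2^{k+e-2}\ge2^{k+2}$. Then $v\in\Gamma^+\setminus N$, and the order of $v$ is halved modulo $N_1$.
The element $u=v^{|v|/4}$ has order $4$ and is a square, so it centralizes $N_1$. Thus every element of $uN_1$ has order $4$.
Now $uN_1$ is the involution in $\gen{vN_1}$. By Lemma~\ref{lem:tight}~$(i)$ for $\Gamma/N_1$, it is also the involution in $\gen{gN_1}$ for every $g\in\Gamma^+\setminus N$.
Therefore $|g|=2|gN_1|=2^k|gN|$.
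\end{proof}

Tightness is preserved by the quotients that occur in Lemma~\ref{lem:split}.

\begin{lemma}
\label{lem:quotient}
Let $\Gamma$ be tight with parameters $(k,e)$, where $e\ge4$.
\begin{enumerate}[$(i)$]
\item The group $\Gamma/\gen c$ is tight with parameters $(k,e-1)$, with $N^*/\gen c$ in the role of $N$.
\item Let $t\ne c$ be a central involution. Then $t\in N$, and $\Gamma/\gen t$ is tight with parameters $(k-1,e+1)$, with $N/\gen t$ in the role of $N^*$ and the image of $c$ in the role of $c$.
\end{enumerate}
In both cases the type is unchanged, and rotations map to rotations.
\end{lemma}
\begin{proof}
$(i)$ Use the subgroups $N_j^*/\gen c$ and $\Gamma^+/\gen c$. Condition $(a)$ holds by Lemma~\ref{lem:tight}~$(ii)$, and $\Gamma/N^*$ is cyclic or dihedral of order $2^{e-1}$ according to the type of $\Gamma$.
For $g\in\Gamma^+\setminus N^*$, both orders in $(c)$ are halved.

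$(ii)$ We have $t\in N$ by Lemma~\ref{lem:tight}~$(iii)$. By Lemma~\ref{lem:tight}~$(i)$, the elements of $\Gamma^+\setminus N$ keep their orders modulo $\gen t$, so $w(\Gamma/\gen t)=w(\Gamma)=k+e-2$.
Proposition~\ref{prop:tight} shows that $\Gamma/\gen t$ is tight with parameters $(k-1,e+1)$. Let $M/\gen t$ play the role of $N$ in it.
Then $M$ has order $2^{2k-1}$ and exponent at most $2^k$, so $M$ has index $2$ in $N$ by Lemma~\ref{lem:tight}~$(iii)$.
Thus $\Gamma/N$ is the quotient of the narrow group $\Gamma/M$ by its unique normal subgroup of order $2$. The remaining assertions follow.
\end{proof}

\section{Perfect Sets in Tight Groups}
\label{sec:pieces}

In Sections~\ref{subsec:four} and~\ref{subsec:admissible} we generalize the pieces $F_0$ and $F_1$ of Example~\ref{ex:modular}, respectively. The second construction omits one family of groups, which we treat in Section~\ref{subsec:exceptional}.

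\subsection{Unions of Four Cosets}
\label{subsec:four}

\begin{prop}
\label{prop:four}
Let $\Gamma$ be tight with parameters $(k,e)$, where $k\ge1$. Then every union of four distinct cosets of $N$ is perfect.
\end{prop}
\begin{proof}
Write $N_1=\gen{c,t}$ and let $C$ be its centralizer. We show that any two cosets of $N$ have a union that is perfect modulo $\gen c$, and that some two of the four given cosets have a $c$-perfect union. The result then follows from Lemma~\ref{lem:split}~$(i)$.

\emph{Step 1.} We claim that $N/\gen c$ and $N/N_1$ are balanced. Their orders are $2^{2k-1}$ and $2^{2k-2}$, so we may assume $k\ge2$. Put $B=N_{k-2}^*$.
The image of $\gen x$ in $\Gamma^+/B$ has index $4$ and order at least $8$, so it meets each of its $\Gamma$-conjugates nontrivially. Its involution $h_{k-1}B$ is therefore central in $\Gamma/B$.
The normal subgroup $N_{k-1}/B$ of order $2$ is also central. So $N/B$ contains the central four-group $N_{k-1}^*/B$ with index $2$, and is abelian of exponent at most $4$.
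Hence $W(N)\le B$. By Lemma~\ref{lem:tight}~$(ii)$, $B/\gen c$ has exponent at most $2^{k-2}$, which proves the claim.

Now apply Theorem~\ref{thm:balanced}, and Lemma~\ref{lem:split}~$(i)$ for the central involution $t\gen c$ of $\Gamma/\gen c$. This shows that every union of two cosets of $N$ is perfect modulo $\gen c$.

\emph{Step 2.} If $N\not\le C$, then every union of two cosets of $N$ is $c$-perfect, by Corollary~\ref{cor:golay}~$(i)$ and translation.

Suppose $N\le C$. Two of the four cosets lie in the same coset of $C$, so their union is a translate of $N\cup gN$ for some $g\in C$.
By Lemma~\ref{lem:split}~$(ii)$ in the group $C$, and Theorem~\ref{thm:balanced}, it suffices to show that $N/\gen t$ and $N/\gen{tc}$ are balanced. Again we may assume $k\ge2$.
The group $N^*$ of order $2^{2k+1}$ is balanced, because $W(N^*)\le N_{k-1}$ by Lemma~\ref{lem:tight}~$(ii)$. It centralizes $N_1$, because $h_k$ is a square.
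By Lemma~\ref{lem:maximal}, it has a maximal subgroup $K$ with $w(K)\le k-2$.
Then $K$ has exponent at most $2^k$, whereas the elements of $N^*\setminus N$ have order $2^{k+1}$. So $K=N$, and $w(N)\le k-2$ as required.
\end{proof}

\subsection{Admissible Sets}
\label{subsec:admissible}

For the rest of Section~\ref{sec:pieces}, let $\Gamma$ be tight with parameters $(k,e)$, where $e\ge4$. The group $\Gamma/N^*$ is then cyclic or dihedral, of order at least $8$.

\begin{defn}
Let $x$ be a rotation. Let $s$ be an odd power of $x$ if $\Gamma$ has cyclic type, and an element outside $\Gamma^+$ if $\Gamma$ has dihedral type.
Let $X$ be a cube in the subgroup $\gen{x^2}$ of $\Gamma/N^*$, and suppose the subset
\[
Y=\{1,x\}X\{1,s\}
\]
of $\Gamma/N^*$ has size $4|X|$. The preimage in $\Gamma$ of such a set $Y$ is called \emph{admissible}.
\end{defn}

A \emph{leaf} of $\Gamma$ is a narrow quotient $\Gamma/L$ with $c\notin L$. These are the groups at which repeated use of Lemma~\ref{lem:split}~$(ii)$ can end without Proposition~\ref{prop:golay} becoming available.
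By Lemma~\ref{lem:tight}~$(iii)$, each leaf maps onto $\Gamma/N$. So the leaves are cyclic in cyclic type and noncyclic in dihedral type.
In the latter case the maximal subgroup $\Gamma^+/L$ has a cyclic quotient of order at least $8$, and so is cyclic. In both cases $\Gamma^+/L$ is generated by the image of $x$, which has order $|x|$. Therefore
\begin{equation}
\label{eqn:leaf}
\mbox{every leaf of $\Gamma$ has order $2^{k+e}$.}
\end{equation}

In dihedral type, each of $s^2$ and $(xs)^2$ maps to $1$ or $c$ in each leaf.
We say that $\Gamma/L$ is of the \emph{first kind} if $s^2\in L$, and of the \emph{second kind} if $(xs)^2\in L$.
A leaf is dihedral, semidihedral or quaternion according as it is of both kinds, exactly one kind or neither kind. A different choice of $x$ and $s$ can only interchange the two kinds.
We call $\Gamma$ \emph{exceptional} if it has dihedral type, is generated by two elements, has no dihedral leaf, and has a leaf of each kind.

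\begin{prop}
\label{prop:admissible}
Suppose that $k\ge1$, that $\Gamma$ has no cyclic or dihedral leaf, and that $\Gamma$ is not exceptional. Then every admissible set $S$ is $c$-perfect.
\end{prop}
\begin{proof}
We use induction on $k$. Let $S$ be the preimage of $Y=\{1,x\}X\{1,s\}$, and let $C$ be the centralizer of $N_1$.

\emph{Case 1: $N_1$ is not central.}
If $N^*\not\le C$, apply Corollary~\ref{cor:golay}~$(i)$. Otherwise $C/N^*$ is a maximal subgroup of $\Gamma/N^*$, and so contains $X$.
In cyclic type we have $x,s\notin C$, and Proposition~\ref{prop:golay} applies.

In dihedral type we calculate in the dihedral group $\Gamma/N^*$. Since $X$ is a cube in $\gen{x^2}$, we have $X^{-1}=x^{-2u}X$ for some integer $u$. Put $r=x^{2u+1}s$. Then $rX=xXs$, $rXs=xX$ and $rXx=Xs$, so that
\[
Y=\{1,x\}X\{1,s\}=\{1,r\}X\{1,s\}=\{1,r\}X\{1,x\}.
\]
The elements $x,s,r$ lie in the three nontrivial cosets of $\gen{x^2}$, so two of them lie outside $C/N^*$. Apply Proposition~\ref{prop:golay} to the corresponding factorization.

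\emph{Case 2: $N_1=\gen{c,t}$ is central and $k=1$.}
By Lemma~\ref{lem:quotient}~$(ii)$, both $\Gamma/\gen t$ and $\Gamma/\gen{tc}$ are leaves. So $\Gamma$ has dihedral type and $\Gamma/N$ is dihedral.
Let $\hat X$ be the preimage of $X$ in $\Gamma/N$, which is a cube in $\gen{x^2}$. The image of $S$ in $\Gamma/N$ has the two partitions
\[
\hat X\{1,s\}\ \cup\ x\hat X\{1,s\} \qquad\mbox{and}\qquad \hat X\{1,xs\}\ \cup\ \hat X\{1,xs\}x .
\]
If $s^2$ maps to $c$ in both leaves, apply Lemmas~\ref{lem:quaternion} and~\ref{lem:split}~$(ii)$ to the first partition. If $(xs)^2$ maps to $c$ in both, use the second.
Otherwise one leaf is of the first kind and the other is of the second kind. Then $s^2\in\{t,tc\}$, so $\Gamma/\gen{s^2}$ is narrow. As $s^2\in\Phi(\Gamma)$, the group $\Gamma$ is generated by two elements and is exceptional, contrary to hypothesis.

\emph{Case 3: $N_1$ is central and $k\ge2$.}
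Lift the generators of $X$ to powers of $x^2$ in $\Gamma$, so obtaining a lift $\tilde Y$ of $Y$. Then $S$ is the disjoint union of $\tilde YN$ and its translate $\tilde YNh_k$.
Let $t\ne c$ be any central involution. By Lemma~\ref{lem:quotient}~$(ii)$, the image of $\tilde YN$ is admissible in both $\Gamma/\gen t$ and $\Gamma/\gen{tc}$, and the leaves of these groups are leaves of $\Gamma$.
By induction and Lemma~\ref{lem:split}~$(ii)$, it is therefore enough to choose $t$ so that neither quotient is exceptional.

Any $t\in N_1\setminus\gen c$ will do, unless $\Gamma$ has dihedral type and has a leaf of each kind. Assume this is so; then $\Gamma$ is not generated by two elements. Let $J$ be the intersection of the kernels of all the leaves.

Suppose $J=1$, and put $t=s^2$. This element maps to $1$ or $c$ in every leaf, and both values occur, so it is a central involution different from $c$.
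The group $\Gamma/\gen t$ has no leaf of the second kind, and $\Gamma/\gen{tc}$ has none of the first kind.

Suppose $J\ne1$. We claim that $J\le\Phi(\Gamma)$. Let $\pi$ be the projection onto a leaf, and let $\epsilon:\Gamma\to\Z/2\Z$ be any homomorphism.
Since $c$ is a square, $g\mapsto\pi(gc^{\epsilon(g)})$ is a homomorphism onto the same narrow group, and its kernel does not contain $c$. This map and $\pi$ are both trivial on $J$, so $\epsilon(J)=0$, proving the claim.
Now take $t$ to be a central involution of $\Gamma$ in $J$. Then $\Gamma/\gen t$ is not generated by two elements, and $\Gamma/\gen{tc}$ has no leaves.
\end{proof}

\subsection{The Exceptional Groups}
\label{subsec:exceptional}

We first determine the exceptional groups. The commutator argument used is of the type introduced by Blackburn \cite{blackburn} to recognize metacyclic groups.

\begin{lemma}
\label{lem:exceptional}
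If $\Gamma$ is exceptional, then there are a rotation $x$ and an element $s\notin\Gamma^+$ such that
\[
\Gamma=\gen x\rtimes\gen s,\qquad |s|=2^{k+1},\qquad x^s=x^{-1}c.
\]
\end{lemma}
\begin{proof}
Take any rotation $x$ and any $s\notin\Gamma^+$. They are independent modulo $\Phi(\Gamma)$, and so generate $\Gamma$.

Let $\psi$ be a complex linear character of $\Gamma/W(\Gamma)$. It takes values $\pm1$ at $s^2$ and $(xs)^2$; suppose these values differ.
There is a semidihedral leaf of each kind, and each has a faithful $2$-dimensional representation sending $c$ to $-I$. One of these representations, $\rho$, satisfies $\rho(s^2)=\psi(s^2)I$ and $\rho((xs)^2)=\psi((xs)^2)I$.
Then the representation $\psi\rho$ of $\Gamma$ sends both $s^2$ and $(xs)^2$ to $I$, and sends the fourth power $c$ to $-I$. Its image is a dihedral leaf, which is a contradiction.

Hence $\psi(x^2)=1$ for all such $\psi$. So $x^2\in W(\Gamma)$, and $x^2\equiv g^4$ modulo $\Gamma'$ for some $g$. Replacing $x$ by the rotation $xg^{-2}$, we may assume $x^2\in\Gamma'$.

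We claim that $\Gamma'=\gen{x^2}$. Let $\gamma_2\ge\gamma_3\ge\cdots$ be the terms of the lower central series of $\Gamma/\Phi(\Gamma')$, so that $\gamma_2$ is elementary abelian.
The group $\gamma_2/\gamma_3$ is generated by $[x,s]$ and so has order at most $2$.
Also $x^2\notin\gamma_3$, since $\Gamma$ has a dihedral quotient of order $8$ in which $x$ has order $4$. Hence $[x,s]\equiv x^2$ modulo $\gamma_3$.
It follows that $\gamma_3/\gamma_4$ is generated by $[x^2,x]=1$ and by
\[
[x^2,s]=[x,s]^x[x,s]=[[x,s],x]\equiv[x^2,x]=1 \pmod{\gamma_4}.
\]
So $\gamma_3=1$, and $x^2$ generates $\Gamma'/\Phi(\Gamma')$. This proves the claim.

Therefore $\gen x$ is normal, and $\Gamma/\gen x$ is cyclic of order $2^{k+1}$, generated by $s$.
Let $\Gamma/L$ be a leaf of the first kind. Then $\gen x\cap L=1$ and $s^2\in L$, so $\gen x\cap\gen s=1$. The relation $x^s=x^{-1}c$ holds in the semidihedral group $\Gamma/L$, and hence in $\Gamma$.
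\end{proof}

For these groups we build a perfect set directly, by interleaving the supports of its pieces.

\begin{prop}
\label{prop:exceptional}
Let $\Gamma$ be exceptional with $k\ge1$, and let $x,s$ be as in Lemma~$\ref{lem:exceptional}$. Then the set $S=\{1,x,x^2,x^3\}\{1,s\}N^*$ is perfect.
\end{prop}
\begin{proof}
The element $y=s^2$ is central of order $2^k$. Also $(xs)^2=cy$, and $s$ inverts $\gen{x^2}$.
For $1\le j\le k$, let $B_j$ be the normal abelian subgroup $\gen{h_j}\times\gen y$ of $\Gamma^+=\gen x\times\gen y$. By Definition~\ref{defn:tight}~$(c)$ we have $B_k=N^*$.
Partition $P=\{1,x^2\}B_k$ into the sets
\[
P_0=B_1,\qquad P_j=B_{j+1}\setminus B_j\quad(1\le j<k),\qquad P_k=x^2B_k.
\]
For $j\ge1$, the set $P_j$ is a coset of $B_j$, and $|P_j|=|P_0|+\dots+|P_{j-1}|$.
Then $S=P\{1,x,s,xs\}$ is partitioned by the sets
\[
T_0=P_0\{1,xs\},\quad V_0=P_0s,\qquad T_j=P_j\{1,s\},\quad V_j=P_jxs\quad(1\le j\le k),\qquad U=Px.
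\]
Each of these is a union of cosets of $B_1=\gen{h_1,y}$. Put $T=\bigcup_jT_j$ and $V=\bigcup_jV_j$.

\emph{Step 1: $T$ is $c$-perfect.}
We show by induction on $j$ that $T_0\cup\dots\cup T_j$ is $c$-perfect modulo $\gen{y^{2^j}}$. For $j=0$ this is Lemma~\ref{lem:quaternion}, applied to $\gen{h_1}$ and $xs$.
For $j\ge1$, by Lemma~\ref{lem:split}~$(ii)$ it suffices to show that the translate $B_j\{1,s\}$ of $T_j$ is $c$-perfect modulo $\gen{cy^{2^{j-1}}}$.
When $j=1$ this is Lemma~\ref{lem:quaternion}, applied to $\gen{h_1}$ and $s$.
When $j\ge2$, the element $t=h_1y^{2^{j-2}}$ of $B_1$ is an involution in the quotient, with $t^x=t$ and $t^s=tc$. So $\gen{c,t}$ is a noncentral normal four-group there, whose centralizer is the image of $\Gamma^+$. Apply Proposition~\ref{prop:golay} to
\[
B_j\{1,s\}=\{1,h_js\}B_{j-1}\{1,s\}.
\]

\emph{Step 2: $V$ is $h_1$-perfect modulo $\gen c$.}
We show in the same way that $V_0\cup\dots\cup V_j$ is $h_1$-perfect modulo $\gen{c,y^{2^j}}$. The case $j=0$ is trivial, because $B_1/\gen{c,y}$ has order $2$.
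For $j\ge1$, the set $V_j$ is a translate of $B_j$. The group $B_j/\gen{c,h_1y^{2^{j-1}}}$ is abelian of order $2^{2j-1}$ and exponent $2^j$, and so is balanced. Apply Theorem~\ref{thm:balanced} and Lemma~\ref{lem:split}~$(ii)$.

\emph{Step 3: $U$ is perfect modulo $\gen{h_1}$.}
The image of $U$ consists of two cosets of $B_k/\gen{h_1}\cong C_{2^{k-1}}\times C_{2^k}$. This group is balanced, and so is its quotient $C_{2^{k-1}}^2$ by the central involution $y^{2^{k-1}}$. Apply Theorem~\ref{thm:balanced} and Lemma~\ref{lem:split}~$(i)$.

Since $|U|=|V|=\frac12|T|$, Lemma~\ref{lem:split}~$(i)$ shows first that $U\cup V$ is perfect modulo $\gen c$, and then that $S$ is perfect.
\end{proof}

\section{Proof of Main Result}
\label{sec:proof}

It remains to partition a tight group into sets of the forms considered in Section~\ref{sec:pieces}.

\begin{proof}[Proof of Theorem~$\ref{thm:main}$]
Necessity is Theorem~\ref{thm:necessary}. Let $G$ have order $2^{2d+2}$ and no cyclic or dihedral quotient of order greater than $2^{d+2}$.
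If $w(G)\le d$, then $G$ is balanced and $G\in{\cal H}$ by Theorem~\ref{thm:balanced}.
Otherwise, by Proposition~\ref{prop:tight}, $G$ is tight with parameters $(k,2f+2)$, where $f\ge1$ and $k+f=d$.

Put $G_f=G$, and for $j=f,f-1,\dots,1$ put $G_{j-1}=G_j/\gen{c_j}$, where $c_j$ is the involution $c$ of $G_j$.
By Lemma~\ref{lem:quotient}~$(i)$, each $G_j$ is tight with parameters $(k,f+2+j)$.
By \eqref{eqn:leaf}, for $j\ge1$ each leaf of $G_j$ is a quotient of $G$ of order $2^{d+2+j}$, and so is neither cyclic nor dihedral.
For $j\ge2$ there is no leaf at all, since its quotient by its center would be dihedral of order at least $2^{d+3}$. In particular, among $G_1,\dots,G_f$ only $G_1$ can be exceptional.

If $k=0$, then $G$ is a leaf of itself. So $f=1$, and $G$ is semidihedral or quaternion of order $16$. It has a quaternion subgroup $Q$ of index $2$. This subgroup is $c_1$-perfect by Lemma~\ref{lem:quaternion}, and the four-group $Q/\gen{c_1}$ is balanced. Applying Lemma~\ref{lem:split}~$(i)$ to the two cosets of $Q$ gives $G\in{\cal H}$, as is well known.

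Now let $k\ge1$. Let $\Delta$ be the quotient of $G_0$ by its subgroup $N$, which is also the quotient of $G_1$ by its subgroup $N^*$. It is cyclic or dihedral of order $2^{f+2}$.
Choose a rotation $x$ of $G$ and, in dihedral type, an element $s\notin G^+$. If $G_1$ is exceptional, choose these to be lifts of the elements of Lemma~\ref{lem:exceptional}.
For $1\le j\le f$, let $X_j$ be the cube $\{1,x^2\}\{1,x^4\}\cdots\{1,x^{2^{j-1}}\}$ in $\Delta$, so that $\{1,x\}X_j=\{x^i:0\le i<2^j\}$. Define $Y_j\subseteq\Delta$ by
\[
\begin{array}{ll}
Y_j=\{x^{i},x^{-i}: 2^j-1\le i\le2^{j+1}-2\}=x^{2-2^{j+1}}\{1,x\}X_j\{1,x^{3(2^j-1)}\} & \mbox{in cyclic type},\\[1ex]
Y_j=\{x^i,x^is: 2^j\le i<2^{j+1}\}=x^{2^j}\{1,x\}X_j\{1,s\} & \mbox{in dihedral type}.
\end{array}
\]
The order of $x$ in $\Delta$ is $2^{f+2}$ and $2^{f+1}$, respectively. So in each case the $Y_j$ are pairwise disjoint, and $|Y_j|=2^{j+1}$.
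Let $Y_0$ consist of the four remaining elements of $\Delta$. Then $|Y_j|=|Y_0|+\dots+|Y_{j-1}|$ for $j\ge1$.

Let $R_j$ be the preimage of $Y_0\cup\dots\cup Y_j$ in $G_j$. We show by induction on $j$ that $R_j$ is perfect.
For $j=0$ this is Proposition~\ref{prop:four}.
If $j=1$ and $G_1$ is exceptional, then $Y_0\cup Y_1=\{1,x,x^2,x^3\}\{1,s\}$, and Proposition~\ref{prop:exceptional} applies.

In all other cases, let $S_j$ be the preimage of $Y_j$ in $G_j$. The group $\Delta$ is the quotient of $G_j/N^*$ by a subgroup of $\gen{x^2}$, where $N^*$ refers to $G_j$. The preimage of $X_j$ in $G_j/N^*$ is therefore a cube in $\gen{x^2}$, and $S_j$ is a translate of an admissible set.
By Proposition~\ref{prop:admissible}, $S_j$ is $c_j$-perfect.
The set $R_j\setminus S_j$ has the same size as $S_j$. It is the preimage of $R_{j-1}$, and so is perfect modulo $\gen{c_j}$. Hence $R_j$ is perfect by Lemma~\ref{lem:split}~$(i)$.

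Since $R_f=G$, we conclude that $G\in{\cal H}$.
\end{proof}

We illustrate the proof with the groups of order $64$ and $256$ that were the last of their orders to be resolved \cite[Section~4.4]{applebaum}.

\begin{example}
The group of Example~$\ref{ex:modular}$ is tight of cyclic type, with $k=f=1$. Here $\Delta\cong C_8$ and $Y_1=x^{-2}\{1,x,x^3,x^4\}$, which gives a translate of the partition used in that example.

Yolland's group $\gen{x,s: x^{64}=s^4=1,\ sxs^{-1}=x^{47}}$ is tight of dihedral type, with $k=1$ and $f=2$. Its quotient $G_1=G/\gen{x^{32}}$ is exceptional.
The set $\{1,x,x^2,x^3\}\{1,s\}\gen{x^8,s^2}$ is perfect modulo $\gen{x^{32}}$ by Proposition~$\ref{prop:exceptional}$, and its complement is $x^{32}$-perfect by Proposition~$\ref{prop:admissible}$.
\end{example}

\section{Future Directions}
\label{sec:future}

We close with three problems suggested by the proof.

\begin{enumerate}[D1.]
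\item
A group of order $4n$ is $z$-perfect exactly when it contains a $(2n,2,2n,n)$ difference set relative to $\gen z$, that is, when it is a Hadamard group in the different sense of Ito \cite{ito}. Corollary~\ref{cor:golay}~$(ii)$ and Theorem~\ref{thm:balanced} give sufficient conditions for a $2$-group to have this property. Find a necessary and sufficient condition.

\item
Our construction involves many choices of four-groups, cubes and translates. Estimate the number of inequivalent difference sets and designs that it produces in a given group.

\item
Find analogues of Proposition~\ref{prop:golay} for normal subgroups $C_p^2$ with $p$ odd, and apply them to McFarland difference sets and to semiregular relative difference sets in nonabelian groups.
\end{enumerate}

\end{document}
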